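\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{define}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\bB}{\mathbf B}
\newcommand{\be}{\mathbf e}
\newcommand{\bm}{\mathbf m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\vr}{\varrho}
\newcommand{\ep}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Div}{\operatorname{div}}

\title[Tangent flows of Brakke flows of surfaces]{Uniqueness of tangent flows for Brakke flows of surfaces at almost every time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that a 2-dimensional integral Brakke flow, in any codimension, has a unique tangent flow (for negative times) at every point outside a set of parabolic Hausdorff dimension at most 1. In particular, except for a set of times of Hausdorff dimension at most $\frac12$, the tangent flow is unique at every point of the moving surface. Nothing is assumed about multiplicity, topology or the type of the singularities. The proof combines an $L^2$ curvature estimate, obtained from the monotonicity formula with several centers, with a \L ojasiewicz inequality for integral varifolds near the cone over an arbitrary geodesic net.
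\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
The aim of this paper is to show that the singularities of a weak mean curvature flow of surfaces have, with few exceptions, a well defined infinitesimal shape. The flows are the 2-dimensional integral Brakke flows \cite{Br} in an open subset of $\R^N$. They include the weak continuations of smooth flows in any codimension. They also include the motion of grain boundaries in $\R^3$ constructed by Kim--Tonegawa \cite{KiT}, in which sheets may meet along curves and curves at vertices.

By Huisken's monotonicity formula \cite{Hu,Il}, the parabolic dilations of a Brakke flow about a point converge along subsequences to \emph{tangent flows}, which are self-similar for negative times. Whether this self-similar part is independent of the subsequence is a basic open problem. For weak flows the question is not confined to a few instants, because junction curves and vertices can persist through whole intervals of time.

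Most known results prescribe the tangent flow and require multiplicity 1. Following Simon \cite{Si1}, uniqueness was proved by Schulze \cite{Sch} for smooth compact shrinkers, by Colding--Minicozzi \cite{CM2} for round cylinders, and by Chodosh--Schulze \cite{CS} for smooth asymptotically conical shrinkers. For embedded surfaces in $\R^3$ at the first singular time, multiplicity 1 is due to Bamler--Kleiner \cite{BK}, and the recent preprint \cite{OA} gives uniqueness with no prescribed model. Among singular models, the static triple junction was treated by Tonegawa--Wickramasekera \cite{TW} for curves, and by Stuvard--Tonegawa \cite{ST} in all dimensions under a structural hypothesis. Lotay--Schulze--Sz\'ekelyhidi \cite{LSS} treat transverse pairs of planes in Lagrangian flows, and Fang--Han \cite{FH} treat classes of minimal cones with smooth link and cylinders over them. For general Brakke flows, Liu--Workman \cite{LW} prove that there is a unique, planar, tangent flow at almost every point. For surfaces this excludes a null set for the 4-dimensional parabolic measure, and that set contains all junctions.

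Our main result (Theorem \ref{main} below) is the following.

\noindent
{\bf Theorem 1}. \emph{A 2-dimensional integral Brakke flow has a unique tangent flow at each point outside a set of parabolic Hausdorff dimension at most 1. In particular, at all times outside a set of Hausdorff dimension at most $1/2$, the tangent flow is unique at every point.}

A moving junction curve sweeps out a set of parabolic dimension 3, and a moving vertex or branch point sweeps out a set of dimension 2. So the theorem reaches all of these. Their tangent flows are cones over geodesic nets in the sphere, with any multiplicities and any number of edges at a vertex. The main analytic ingredient is an inequality valid near all such cones (Theorem \ref{loj}).

\noindent
{\bf Theorem 2}. \emph{Suppose that an integral 2-varifold of bounded mass in an annulus satisfies $\int(|x^\perp|^2+|H|^2)\le\delta^2$. Then the mean length of its spherical cross sections is within $\delta^{1+\beta}$ of a fixed discrete set, where $\beta>0$.}

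The usual approach to such an inequality writes the varifold as a graph over the cone, at least away from a rigid singular set \cite{AA2,Si1,Si2,CES}. That is not available here. Vertices may split, and an edge of higher multiplicity may hide sheets that meet many times or are joined by small necks.

\noindent
{\bf An outline of the proof of Theorem 1:} We take from \cite{TW} the scheme behind its a priori estimates. There the excess of length is bounded superlinearly in terms of curvature and height \cite[Prop.\,4.2]{TW}. An $L^2$ bound for $H$ is then paired with the monotonicity formula centered at the junction at other times \cite[Props.\,4.5 and 5.1]{TW}, so that $H$ and $x^\perp$ are controlled separately and not only in Huisken's combination. In our setting, several centers are used to bound both quantities by the drops of the Gaussian ratios. Theorem 2 takes the place of the length estimate, and bounds the Gaussian excess by a power of these drops greater than $\frac12$. A set of dimension greater than 1 supplies suitable centers at a positive proportion of scales. Averaging over such a set gives a rate of decay that implies uniqueness.

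For Theorem 2 we regard a cross section as a network with errors of size $\delta$. A blow-up argument shows that it is flat away from $\delta^{-o(1)}$ small balls. From this we deduce that sheets leaving a junction stay close to fixed rays. An induction on the density then reduces the number of junctions to a bounded one, and a finite dimensional inequality completes the proof.

Several other ideas are borrowed. Averaging a \L ojasiewicz inequality along the singular set goes back to Simon \cite{Si4}. The use of several centers is a quantitative form of the splitting principle of \cite{Wh,CHN}, and it relies on identities like those of \cite{CM1}. The count of scales is in the spirit of \cite{SSS}. The induction on multiplicity is modeled on the proof that a system of particles has finitely many collisions \cite{Va}. The finite dimensional step is a variant of Kurdyka's argument \cite{Ku}.

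\noindent
{\bf Organization of the paper:} Sec.\,2 contains the notation and the precise statements. The curvature estimate is proved in Sec.\,3. Secs.\,4--7 describe the cross sections of a nearly conical varifold, and Sec.\,8 deduces Theorem \ref{loj}. Theorem \ref{main} is proved in Sec.\,9. Sec.\,10 records a further consequence, concerning minimal surfaces of quadratic area growth.

\section{Notation, background and the main theorems}
\subsection{Basic notation}
Let $N\ge3$ and let $S$ be the unit sphere of $\R^N$. We write $x=e^s\omega$ with $\omega\in S$. Functions and vector fields on $S$ are extended so as to be independent of $s$. Euclidean balls are denoted by $B_r(x)$ and geodesic balls in $S$ by $B(x,r)$.

A \emph{plane} is a 2-dimensional linear subspace, identified with its orthogonal projection. For a plane $P$ we put $y_P=P^\perp\omega$, and we let $\xi_P$ be the polar angle of $P\omega$ in $P$. The \emph{height} of a set over $P$ is the supremum of $|y_P|$ on it.

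Fix an even function $\psi\in C_c^\infty((-1,1))$ which is the square of a smooth function, is positive on $[-\frac12,\frac12]$, and has integral 1. Put $\psi_d(s)=d^{-1}\psi(s/d)$.

\subsection{Varifolds}
For an integral 2-varifold $V$ we denote the weight by $\|V\|$, the tangent plane by $T$ and the generalized mean curvature by $H$. We write $v=v^T+v^\perp$ for the decomposition of a vector relative to $T$. We use Allard's rectifiability and compactness theorems \cite{All}, the fact that $H\perp T$ almost everywhere \cite[5.8]{Br}, and the following three results.

(V1) A stationary integral 1-varifold is a locally finite union of geodesic segments with integer multiplicities \cite{AA1}. We call it a \emph{net}. Its densities are integer multiples of $\frac12$.

(V2) Suppose that $V$ has bounded mass and that $\|H\|_{L^2}\le\delta$ is small. Then interior balls centered on the support have mass between $cr^2$ and $Cr^2$. For $0\le g\le1$ and $\sigma<r$,
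\begin{equation}\label{mv}
\frac1{\sigma^{2}}\int_{B_\sigma(p)}g\,d\|V\|\le\frac1{r^{2}}\int_{B_r(p)}g\,d\|V\|+\int_{B_r(p)}\frac{|(\nabla g)^T|}{\max\{\sigma,|x-p|\}}\,d\|V\|+C\delta .
\end{equation}
This is the monotonicity formula of \cite[\S1]{Si3}, with the test field multiplied by $g$.

(V3) Let $p\in P$. Suppose that, after scaling, $V$ is sufficiently close in $B_r(p)$ to $P$ with multiplicity $Q\geq 1$, and that $\|H\|_{L^2}$ is small. Then for bounded $\Phi$ supported in $P\cap B_{r/10}(p)$,
\begin{multline*}
\Big|\int_{B_{r/5}(p)}\Phi(Px)\,d\|V\|-Q\int_P\Phi\Big|\\
\le C\sup|\Phi|\int_{B_r(p)}\big(|T-P|^2+r^{-2}|P^\perp x|^2+r^2|H|^2\big)d\|V\|.
\end{multline*}
This follows from the multivalued Lipschitz approximation \cite[5.4]{Br} and the area formula.

\subsection{Hypotheses and the main theorems}
Let $U\subset\R^N$ be open, $I$ an open interval, $\{V_t\}_{t\in I}$ a family of 2-varifolds in $U$, and $u$ a bounded Borel vector field on $U\times I$. Assume:
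\begin{itemize}
\item[(A1)] for a.e.\ $t$, $V_t$ is integral and has generalized mean curvature $H$, and $|H|^2$ is locally integrable with respect to $d\|V_t\|dt$;
\item[(A2)] $\|V_t\|(B_r(x))\le E_1r^2$ whenever $B_r(x)\subset U$ and $t\in I$;
\item[(A3)] for $0\le\phi\in C^1_c(U\times I)$ and $t_1<t_2$,
\[
\|V_t\|(\phi(\cdot,t))\Big|_{t=t_1}^{t_2}\le\int_{t_1}^{t_2}\!\!\int\Big((\nabla\phi-\phi H)\cdot(H+u^\perp)+\partial_t\phi\Big)d\|V_t\|dt .
\]
\end{itemize}
Integral Brakke flows satisfy these conditions locally with $u=0$. By isometric embedding, integral Brakke flows in a smooth Riemannian manifold satisfy them locally with a bounded $u$.

For $X=(x_0,t_0)$ put $\mu_{X,r}(A)=r^{-2}\|V_{t_0-r^2}\|(x_0+rA)$. For negative times, the tangent flows at $X$ are determined by the subsequential limits of $\mu_{X,r}$. We say that \emph{the tangent flow at $X$ is unique} if $\mu_{X,r}$ converges as $r\to0$. Parabolic dimension refers to the metric $\max\{|x-x'|,|t-t'|^{1/2}\}$.

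\begin{thm}\label{main}
Assume (A1)--(A3). There is a set $\mathcal Z\subset U\times I$ of parabolic Hausdorff dimension at most 1 such that the tangent flow is unique at every point outside $\mathcal Z$. The projection of $\mathcal Z$ to $I$ has Hausdorff dimension at most $\frac12$.
\end{thm}

Let $\mathcal A=\{e^{-3}<|x|<e^3\}$ and
\[
\bm(V)=\int\psi(\log|x|)\,|x|^{-2}\,d\|V\| .
\]
For a cone, $\bm(V)$ is the length of the link. Let $\mathcal D\subset[0,\infty)$ be the set of lengths of nets in $S$, including $0$.

\begin{thm}\label{loj}
The set $\mathcal D$ has no finite accumulation point. Corresponding to $N$ and $\Lambda<\infty$ there exist $\beta,\delta_0>0$ with the following property. If $V$ is an integral 2-varifold in $\mathcal A$ with $\|V\|(\mathcal A)\le\Lambda$, and
\[
\int_{\mathcal A}\big(|x^\perp|^2+|H|^2\big)\,d\|V\|\le\delta^2\qquad\text{with }0<\delta\le\delta_0,
\]
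then $\dist(\bm(V),\mathcal D)\le\delta^{1+\beta}$.
\end{thm}

\noindent
{\bf Remarks:} {\bf (1)} By White's stratification \cite{Wh}, $\mathcal Z$ may be chosen so that the unique tangent flows are stationary cones.

\noindent
{\bf (2)} We do not prove that $\mathcal Z$ is empty. We make no assertion about tangent flows at nonnegative times, where a Brakke flow may lose mass suddenly.

\noindent
{\bf (3)} Stationary varifolds are admissible as time-independent flows. The examples of Kol\'a\v r \cite{Ko} therefore show that integrality cannot be weakened to rectifiability.

\section{A priori estimates I: the $L^2$ curvature estimate}
Fix a compact set $\mathcal K\subset U\times I$, and a smooth cutoff $\chi$ on $U$ which equals 1 near the spatial projection of $\mathcal K$. For $X=(x_0,t_0)\in\mathcal K$ put
\[
\rho_X=\frac{1}{4\pi(t_0-t)}\exp\Big(-\frac{|x-x_0|^2}{4(t_0-t)}\Big),\qquad \Psi_X=H+\frac{(x-x_0)^\perp}{2(t_0-t)},
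\]
\[
G_X(r)=\int\chi\,\rho_X(\cdot,t_0-r^2)\,d\|V_{t_0-r^2}\|+C_0r^2 .
\]
Use $\chi\rho_X$ in (A3), as in \cite{Hu,Il} and \cite[Sec.\,6]{KaT}. For $C_0$ large and $r_1<r_2$ small this gives
\begin{equation}\label{huisken}
G_X(r_2)-G_X(r_1)\ge r_2^2-r_1^2+\frac12\int_{t_0-r_2^2}^{t_0-r_1^2}\!\!\int\chi|\Psi_X|^2\rho_X\,d\|V_t\|dt .
\end{equation}
Put $\Theta(X)=G_X(0+)$.

Let $X_i=(x_i,t_i)$, $0\le i\le3$, be points at mutual parabolic distance at most $r$. We call them \emph{$\gamma$-spread at scale $r$} if two of the $t_i$ differ by at least $\gamma r^2$, or if three of the $x_i$ span a triangle of area at least $\gamma r^2$.

\begin{prop}\label{curv}
Fix $\gamma,\kappa>0$. Suppose that $X_0,\dots,X_3\in\mathcal K$ are $\gamma$-spread at scale $r$, and that
\[
\delta^2=\sum_{i=0}^3\big(G_{X_i}(30r)-G_{X_i}(5r)\big)
\]
is sufficiently small. Then for some $r'\in[10r,20r]$ the varifold $V$ with weight $\mu_{X_0,r'}$ is integral and satisfies
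\[
\int_{\mathcal A}\big(|x^\perp|^2+|H|^2\big)d\|V\|\le C\delta^{2-\kappa},\qquad|2\pi G_{X_0}(r')-\bm(V)|\le C\delta^{3/2}.
\]
\end{prop}
\begin{proof}
By \eqref{huisken}, $\delta\ge r$. Also there is a time $t=t_0-r'^2$ at which $V_t$ is integral and $r^2\sum_i\int\chi|\Psi_{X_i}|^2\rho_{X_i}\le C\delta^2$. We work at this time.

Let $X_*$ be the earliest of the four points. Translate and dilate so that $x_*=0$ and $t_*-t=1$. Then $|x_i|\le1$ and $a_i=t_i-t_*\in[0,\frac1{50}]$. Write $\rho,\Psi$ for $\rho_{X_*},\Psi_{X_*}$. Put $R=|\log\delta|^{2/3}$, so that $\chi=1$ on $B_{3R}$, $e^{CR}=\delta^{-o(1)}$ and $e^{-R^2/100}\le\delta^{20}$. Let $\|\cdot\|$ be the $L^2$ norm on $B_{2R}$ with weight $\rho$. We write $A\lessapprox B$ for $A\le\delta^{-o(1)}B$.

On $B_{2R}$ we have $\rho\le e^{CR}\rho_{X_i}$. Moreover $(a_ix+x_i)^\perp=2(1+a_i)(\Psi-\Psi_{X_i})$. Hence
\begin{equation}\label{diff}
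\|\Psi\|+\|a_ix^\perp+x_i^\perp\|\lessapprox\delta .
\end{equation}
For a polynomial vector field $Y$ with bounded degree and coefficients, the first variation along $\rho Y$, cut off between the radii $R$ and $2R$, gives
\begin{equation}\label{wfv}
\int_{B_{2R}}\big(\Div_TY-\tfrac12Y\cdot x\big)\rho\,d\|V\|=O\big(\|\Psi\|\,\|Y^\perp\|+\delta^{10}\big).
\end{equation}
For $Y=(x_i\cdot x)x+(2-|x|^2)x_i$, the expression in parentheses on the left equals $x_i\cdot x^\perp$. So the inner product of $a_ix^\perp$ and $x_i^\perp$ has modulus $\lessapprox\delta(a_i\|x^\perp\|+\|x_i^\perp\|)+\delta^{10}$. With \eqref{diff} this gives
\[
a_i\|x^\perp\|+\|x_i^\perp\|\lessapprox\delta .
\]
If some $a_i\ge c\gamma$, it follows that $\|x^\perp\|\lessapprox\delta$. Otherwise let $P$ be the plane parallel to the triangle of area $\ge c\gamma$. Then $\|T-P\|\lessapprox\delta$. Taking $Y=P^\perp x$ in \eqref{wfv} gives $\|P^\perp x\|\lessapprox\delta$. Since $|x^\perp|\le|P^\perp x|+|x||T-P|$, we get $\|x^\perp\|\lessapprox\delta$ again. In both cases $\|H\|+\|(x-x_0)^\perp\|\lessapprox\delta$, which is the first estimate.

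Since $\rho_{X_0}\le e^{CR}\rho^{50/51}$ on $B_{2R}$, H\"older's inequality gives
\[
\int_{B_{2R}}|(x-x_0)^\perp|^2\rho_{X_0}\,d\|V\|\le\delta^{3/2}.
\]
The bound for $\Psi_{X_0}$ gives the same for $H$, up to a constant. Now normalize so that $x_0=0$ and $t_0-t=1$. Let $g$ be the radial function, smooth at $0$, with
\[
2g+|x|g'=2\pi\rho_{X_0}-|x|^{-2}\psi(\log|x|).
\]
The right side has integral zero over a plane, so $|g|+|g'|/|x|\le C\rho_{X_0}$. We have $\Div_T(gx)=2g+|x|g'-g'|x^\perp|^2/|x|$. The first variation along $gx$, cut off between the radii $R/2$ and $R$, gives the second estimate.
\end{proof}

\section{A priori estimates II: height and mass near a cross section}
Time plays no role in Secs.\,4--8. We consider a sequence $V_k$ as in Theorem \ref{loj} with $\delta_k\to0$, and we omit the index. All objects may depend on $k$, and ``fixed'' means independent of $k$. We write $A\lesssim B$ if $A\le CB$ with $C$ fixed, and $A\approx B$ if also $B\lesssim A$. We pass to subsequences without comment. A statement proved for every sequence of points and radii holds uniformly. Put $L=|\log\delta|$.

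Let $m=|x|^{-2}\|V\|$ and $\fn=|\omega^\perp|+|x||H|$. Apply the weak type inequality for the maximal function in the variable $s$. After a dilation by a factor in $(e^{-1},e)$, and after replacing $\delta$ by $C\delta$, we may assume that
\begin{equation}\label{good}
\int_{\{|s|<r\}}\fn^2\,dm\le\delta^2r\qquad(0<r\le2).
\end{equation}
The cross section we study is $\Sigma=S\cap\spt\|V\|$.

From now on $\nabla$ is the covariant derivative on $S$. Let $Y$ be a tangent vector field on $S$ and let $\zeta=\zeta(s)$ have compact support. The divergence of $\zeta Y/|x|$ along $T$ is $|x|^{-2}\big(\zeta\tr_T\nabla Y-(\zeta'-2\zeta)\,\omega^\perp\cdot Y\big)$. Therefore
\begin{equation}\label{tan}
\Big|\int\zeta\,\tr_T\nabla Y\,dm\Big|\le\int(|\zeta'|+2|\zeta|)\,\fn\,|Y^\perp|\,dm .
\end{equation}
Next let $\phi$ be a function on $S$, and use the fields $\phi\zeta\omega/|x|$. They show that the image of the measure $\phi|\omega^T|^2m$ under $s$ has a density $M_\phi$ of bounded variation, with
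\begin{equation}\label{flux}
M_\phi'=s_\#\Big[\big(-\nabla\phi\cdot\omega^\perp+2\phi|\omega^\perp|^2+\phi\,|x|H\cdot\omega^\perp\big)m\Big].
\end{equation}
By \eqref{good}, $M_\phi$ is continuous at $0$. So $\nu(\phi)=M_\phi(0)$ defines a measure $\nu$ on $\Sigma$. If $\zeta\ge0$ has integral 1 and is supported in $(-r,r)$, then
\begin{equation}\label{transport}
\Big|\int\phi\zeta\,dm-\nu(\phi)\Big|\le\int_{\{|s|<r\}}\big(|(\nabla\phi)^\perp|\,\fn+(2+\zeta)|\phi|\,\fn^2\big)dm .
\end{equation}
In particular $\nu(S)$ differs by $O(\delta^2)$ from the value of $\bm(V)$ before the dilation.

A \emph{piece} in an open set $O$ is a relatively open and closed subset $W$ of $O\cap\spt\|V\|$. The restriction of $V$ to $W$ is an integral varifold in $O$ with the same mean curvature. So all the formulas above apply to it, with $\nu_W$ the restriction of $\nu$ to $W$. Finite unions, intersections and differences of pieces are pieces.

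For $x\in S$, the \emph{box} $\bB(x,r)$ is $\{\omega\in B(x,r),\ |s|<r\}$. In this section $\delta^{3/2}\lesssim r\le1$. The lemmas are stated for concentric boxes. By covering, they apply to other regions of fixed shape and their fixed compact parts. By \eqref{transport}, $\nu(B(x,r))\le Cr$. The same bound holds for $\psi_d(s-s_0)m$ if $|s_0|\lesssim r$ and $\delta^{1/100}r\le d\le r$.

\begin{lemma}\label{limit}
Let $W$ be a piece in $\bB(x,r)$. After dilation by $1/r$ about $x$, $W$ converges to the cylinder (if $r\to0$) or cone over a net $\Gamma$, as a varifold and locally in Hausdorff distance. Also $\nu_W/r\to\|\Gamma\|$. If $\delta^{1/100}r\le d=o(r)$, then the measures $r^{-1}\psi_d(s)m$ on $W$, together with their tangent planes, converge to $\|\Gamma\|$ together with the planes spanned by the radial direction and the tangent of $\Gamma$.
\end{lemma}
\begin{proof}
Since $\delta^2/r\to0$, the first two assertions follow from compactness, (V2) and \eqref{transport}. In the last assertion, the weights converge by \eqref{transport}, and the limit planes contain the radial direction by \eqref{good}. For bounded $Y$ and $\zeta=\psi_d$, the right side of \eqref{tan} is $\lesssim\delta\sqrt r/d=o(1)$. So the limit comes from a stationary 1-varifold with weight $\|\Gamma\|$. By the rectifiability theorem that varifold is $\Gamma$.
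\end{proof}
We call $\Gamma$ the \emph{limit net at scale $r$}. The lemma shows that a piece which misses $\Sigma$ misses every fixed smaller box.

If $\vr$ is the distance on $S$ from a point and $\be=\nabla\vr$, then
\begin{equation}\label{radial}
\tr_T\nabla\big(\phi(\vr)\be\big)=\phi'|\be^T|^2+\phi\cot\vr\,\big(|\be^\perp|^2+|\omega^\perp|^2\big).
\end{equation}

\begin{lemma}\label{values}
Let $|s_0|\lesssim r$, $\delta^{1/100}r\le d\le r/L$ and $\zeta=\psi_d(s-s_0)$. Let $W$ be a piece in $\{\omega\in B(\omega_0,r),\ |s-s_0|<d\}$ containing $p=e^{s_0}\omega_0$. Let $f$ be a smooth vector valued function on $B(\omega_0,r)$ with $|\nabla f|\le1$. Suppose that
\[
a\ge\delta^2,\qquad a^2\ge Cr\int_W\zeta\,|(\nabla f)^T|^2dm .
\]
Then $g=(1-|f-f(\omega_0)|/a)_+$ satisfies $\int_{W\cap\{\omega\in B(\omega_0,r/2)\}}g\zeta\,dm\ge cr$. Here $c,C$ depend only on $N,\Lambda$.
\end{lemma}
\begin{proof}
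Apply \eqref{mv} at $p$ with radii $\min\{a,d\}/100$ and $d/10$. By Cauchy--Schwarz, the gradient term is at most a constant times $a^{-1}(Ld\int\zeta|(\nabla f)^T|^2)^{1/2}$. This is small if $C$ is large. Hence $\int_{\{\vr<d\}}g\zeta\,dm\ge cd$, where $\vr$ is the distance from $\omega_0$.

Take $Y=g\phi(\vr)\be$ in \eqref{tan}, where $\phi=\min\{\vr/d,1\}$ for $\vr\le r/4$ and $\phi$ decreases linearly to $0$ at $r/2$. The expression \eqref{radial} is at least $1/(2d)$ for $\vr<d$, and at least $-4/r$ elsewhere. Thus
\[
\frac c2\le\frac4r\int_{\{\vr<r/2\}}g\zeta\,dm+\int_{\{\vr<r/2\}}\zeta|(\nabla g)^T|\,dm+O(\delta rd^{-3/2}).
\]
The middle term is small if $C$ is large, and the last term is $o(1)$.
\end{proof}

\begin{lemma}\label{height}
Let $W$ be a piece in $\bB(x,r)$, let $\dist(x,P)\lesssim r$, and put $y=y_P$. Suppose that $\int|y|^2d\nu_W\lesssim h^2r$, where $h\ge L^2\delta\sqrt r$.

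{\rm(a)} If $|s_0|+d\le\frac34r$ and $h\ge\delta\sqrt r\,(r/d)^{3/2}$, then
\[
\int_{W\cap\bB(x,3r/4)}\psi_d(s-s_0)\big(|(\nabla y)^T|^2+|T-P|^2\big)dm\lesssim h^2/r .
\]

{\rm(b)} We have $|y|\lesssim h$ on $W\cap\bB(x,r/2)$. Let $\theta$ be small and fixed, and let $x'\in B(x,r/2)$. Every value of $y$ on $W\cap\bB(x',\theta r)$ is within $C\sqrt\theta h$ of a value on $\Sigma\cap W\cap B(x',2\theta r)$. Moreover $W\cap\bB(x',\theta r)$ is a disjoint union of at most $C$ pieces, on each of which $y$ oscillates by at most $C\sqrt\theta h$. Here $C$ is independent of $\theta$.

{\rm(c)} Suppose that $h=o(r)$. Then the limit net is a geodesic with an integer multiplicity $Q\ge0$, called the \emph{multiplicity} of $W$. Each piece in {\rm(b)} has height at most $C\sqrt\theta h$ over a plane $P'$ with $|P'-P|\lesssim h$. If $\phi=\phi(\xi_P)$ vanishes on $W$ for $\omega\notin B(x,r/2)$, and $r\lesssim d\le r/4$, then
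\[
\Big|\int_W\phi\,\psi_d\,dm-Q\!\int\!\phi\,d\xi\Big|+\Big|\nu_W(\phi)-Q\!\int\!\phi\,d\xi\Big|\lesssim\sup(|\phi|+r|\phi'|)\,\frac{h^2}r .
\]
\end{lemma}
\begin{proof}
(a) Let $\phi$ be a cutoff on $B(x,r)$, and let $M^*$ be the supremum of $M_{\phi^2|y|^2}$ for $W$ over $|s|<\frac9{10}r$. Since $|y|\lesssim r$, we have $|\nabla(\phi^2|y|^2)|\lesssim\phi|y|$. By \eqref{flux} and \eqref{good},
\[
M^*\lesssim h^2r+\delta\sqrt r\,(rM^*+\delta^2r^3)^{1/2}+\delta^2r^3 .
\]
So $M^*\lesssim h^2r$, and $\int_{\{|s-s_0|<d\}}\phi^2|y|^2dm\lesssim dh^2r+\delta^2r^3\lesssim dh^2r$.

Now use \eqref{tan} with $Y=\tilde\phi^2\nabla|y|^2/2$, where $\tilde\phi$ is a smaller cutoff. We have
\[
\tr_T\nabla^2|y|^2/2=|(\nabla y)^T|^2+O(|y|^2),\qquad|T-P|\lesssim|(\nabla y)^T|+|y|.
\]
After absorbing the cross term we get the bound $C(h^2/r+h\delta rd^{-3/2})\lesssim h^2/r$.

(b) Let $p\in W\cap\bB(x',\theta r)$. Apply Lemma \ref{values} with radius $\theta r$, $d=\theta r/L$, $f=y$ and $a=C\sqrt\theta h$. Then apply \eqref{transport} to $g$ times a cutoff. The error is $o(r)$, because $a\gg\delta\sqrt r$. Thus
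\[
\nu_W\big(B(x',2\theta r)\cap\{|y-y(p)|<a\}\big)\ge c\theta r .
\]
As $\nu(B(x',2\theta r))\le C\theta r$, the values $y(p)$ are covered by at most $C$ open balls of radius $3a$. The connected components of the union of these balls define the pieces. The same argument at any $p\in W\cap\bB(x,r/2)$, combined with the $L^2$ bound, gives $|y(p)|\lesssim h$.

(c) The first assertion is the constancy theorem. For $P'$ take the graph over $P$ of $v\mapsto(v\cdot\hat x)y_0$. Here $y_0$ is a value of $y$ on the piece, and $\hat x\in P\cap S$ is nearest to $x'$. The first estimate follows from (V3), (a), (b) and a partition of unity, since $\log|Px|=s+O(h^2)$. The second then follows from \eqref{transport}, because $|(\nabla\phi)^\perp|\lesssim|\phi'||T-P|$.
\end{proof}

Multiplicities add over disjoint pieces, and a piece of multiplicity 0 misses every fixed smaller box.

\section{Blow-up analysis and a covering by flat pieces}
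A piece in $\bB(x,r)$ is \emph{terminal} if $r\le\delta^{3/2}$, or if it has height at most $L^3\delta\sqrt r$ over some plane. Its \emph{center part} is its intersection with $B(x,r/4)\subset S$.

\begin{prop}\label{cover}
There is $K=\delta^{-o(1)}$ such that, for all $x\in S$ and $r\le1$, the set $\Sigma\cap B(x,r)$ is covered by the center parts of at most $K$ terminal pieces in boxes of radius at most $r$.
\end{prop}
\begin{proof}
At the cost of a power of $L$, it suffices to cover center parts of pieces in boxes of radius $r\le1/L$. Say that a piece is of \emph{class $Q$} if its mass in each Euclidean ball $B_\sigma$ inside its box is at most $(Q+\frac12)\pi\sigma^2$. All pieces are of class $Q_0=Q_0(N,\Lambda)$, and pieces of class 0 are empty. For a piece $W$ in $\bB(x,r)$, let $h$ be its least height over a plane, and put $\Phi(W)=hr$.

\emph{Claim.} Fix $\sigma>0$. There is a fixed $M$ such that the center part of any nonterminal piece $W$ of class $Q$ is covered by the center parts of at most $M$ pieces in smaller boxes, with the following property. Each of them is of class $Q$, and those $W'$ which are not of class $Q-1$ satisfy $\sum\Phi(W')^\sigma\le\frac12\Phi(W)^\sigma$.

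Grant the claim and iterate it. A nonterminal piece has $\delta^4\le\Phi\le1$. So at most $2\delta^{-4\sigma}$ nonterminal pieces occur that are not of class $Q-1$. The number $K_Q$ of terminal pieces needed for class $Q$ therefore satisfies $K_Q\le1+3M\delta^{-4\sigma}(1+K_{Q-1})$. Since $\sigma$ is arbitrary, the proposition follows.

It suffices to prove the claim along a subsequence of an arbitrary sequence of nonterminal pieces, with $M$ depending on the subsequence. Let $c$ be a small fixed number. Restricting $W$ to a box of radius $cr$ multiplies $\Phi$ by at most $c$.

Suppose first that $h\approx r$. The limit net has finitely many vertices in the closed quarter ball. Cover them by boxes of radius $cr$. The rest of the net in that ball is covered by finitely many boxes in which $W$ has height $o(r)=o(h)$. The claim follows if $c$ is small.

Suppose now that $h=o(r)$. Let $P$ be an optimal plane and let $Q'\le Q$ be the multiplicity. We may assume $Q'\geq1$. Dilate by $1/r$, and use $\xi,s$ as coordinates on the limit plane. The bounded functions $P^\perp x/h$, multiplied by the weight, converge to $Q'\bar y\,d\xi\,ds$ for some function $\bar y$. It is harmonic, because coordinate functions have Laplacian $H$ on $V$ and $\int_W|H|\lesssim\delta r^{3/2}=o(h)$. It is independent of $s$ by \eqref{transport}, because $\delta\sqrt r=o(h)$. So $\bar y$ is affine.

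Choose linear maps $l:P\to P^\perp$ with $l/h\to\bar y$, and put $g=|P^\perp x-l(Px)|/h$. This function is convex on $\R^N$ and has Lipschitz constant $\lesssim1/h$. The same two arguments show that its weak limit $\bar g$ is subharmonic and independent of $s$. Thus $\bar g\ge0$ is a convex function of $\xi$, and $\{\bar g=0\}$ is an interval, a point, or empty.

Cover the at most two endpoints of this set by boxes of radius $cr$. Near an interior point of the set we have $\int g^2d\nu_W=o(r)$. By Lemma \ref{height}(b), $W$ has height $o(h)$ there over the graph of $l$. At a point where $\bar g>0$, split $W$ in a box of radius $\theta r$ by Lemma \ref{height}(b). If one of the resulting pieces had multiplicity $Q'$, we would have $\bar g\le C\sqrt\theta$ at that point. So for small $\theta$ all of them have multiplicity at most $Q-1$. By \eqref{mv} they are of class $Q-1$ in the box of radius $\theta r/10$. A finite subcover proves the claim.
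\end{proof}

We now fix the parameters
\begin{equation}\label{param}
\lambda=(KL)^{-10},\qquad\ep_0=\lambda^{-5}\delta,\qquad\ep=\lambda^{-6}\delta,\qquad\tau(r)=\ep r^{1/4}.
\end{equation}
Thus $\lambda=\delta^{o(1)}$ and $\ep=\delta^{1-o(1)}$.

\section{A priori estimates III: sheets leaving a junction}
Given $z\in S$, write $\omega=z\cos\vr+\vartheta\sin\vr$, where $\vr=\dist(\cdot,z)$ and $\vartheta\perp z$ is the \emph{direction} of $\omega$. With $\be=\nabla\vr$ we have
\begin{equation}\label{dir}
\vr\,|(\nabla\vartheta)^T|\le C(|\be^\perp|+|\omega^\perp|).
\end{equation}
Let $W$ be a piece in $\{a<\vr<b,\ |s|<\lambda^2\vr\}$, where $\delta^{7/5}\lesssim a<b\le\frac1{10}$. For $v\approx R$ and $d\approx\lambda^3R$ define
\[
F(v)=\int_W\psi_d(\vr-v)\psi_d(s)|\be^T|^2dm,\qquad A(v)=\int_W\psi_d(\vr-v)\psi_d(s)|\be^\perp|^2dm .
\]
Let $Q$ be an integer. An interval $J$ of radii $v\approx R$, with $|J|\gtrsim\lambda R$, is \emph{$Q$-calm} if for all such $d$ the mean of $A$ over $J$ is at most $\gamma_1$ and the mean of $F$ is within $\gamma_1$ of $Q$. Here $\gamma_1=\gamma_1(N,\Lambda)$ is a small constant. In our applications calmness is read off from a limit net by Lemma \ref{limit}.

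\begin{prop}\label{out}
Let $J_0<J_1<\dots<J_n$ be $Q$-calm intervals with $\sup J_{j+1}\le20\inf J_j$. Suppose that $J_0=[R_0,2R_0]$ and $\int_{J_0}A\le w^2/R_0$. Then for every interval $J$ of radii $v\approx R$ lying between $J_0$ and $J_n$,
\[
\int_JA\le C\,(w^2+\ep_0^2R)/R .
\]
The constant depends only on $N$, $\Lambda$ and the ratios implicit in $\approx$.
\end{prop}
\begin{proof}
Work first on a range $v\approx R$ with one value of $d$, and put $\mathcal N=\ep_0^2/R\le\lambda$. Use $Y=\psi_d(\vr-v)\be$ and $\zeta=\psi_d$ in \eqref{tan}. By \eqref{radial}, Cauchy--Schwarz and $(\psi_d')^2\le Cd^{-3}\psi_d$,
\begin{equation}\label{ode}
|F'-A\cot v|\le C\lambda A/R+\mathcal R,\qquad\int\mathcal R\,dv\le C\lambda^{-1}R\,\delta^2d^{-2}\le\mathcal N .
\end{equation}
So $F$ is within $C\gamma_1$ of $Q$ on each calm interval. It is almost nondecreasing, so the same holds between them. Hence $f=Q-F$ satisfies $|f|\le C\gamma_1$ throughout, and $\int A\le C\gamma_1R$ on each range.

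For each dyadic annulus about $z$ fix a covering as in Proposition \ref{cover}. Let $\gamma_2=\gamma_2(N,\Lambda)$ be small, and take $\gamma_1\ll\gamma_2^2$. Call $v$ \emph{regular} if
\begin{itemize}
\item[(i)] the band $|\vr-v|\le3d$ meets no covering box of radius less than $10^3d$;
\item[(ii)] at each point of $\Sigma\cap W$ in this band, $\be$ makes an angle at most $\gamma_2$ with the plane of every terminal piece whose center part contains the point.
\end{itemize}
Condition (i) fails on a set of measure at most $CKd\le\lambda^2R$. If (i) holds and (ii) fails, Lemma \ref{height}(c) at scale $d$ gives $\int_{v-10d}^{v+10d}A\ge c\gamma_2^2d$. So, apart from end portions of length $10d$, the irregular radii in an interval have measure at most
\begin{equation}\label{irr}
\lambda^2R+C\gamma_2^{-2}\int A .
\end{equation}
In particular most radii are regular, in each $J_j$ and in each range.

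Let $v$ be regular. Intersect $W$ with the terminal pieces, near the points of $\Sigma\cap W$ in the band, and take successive differences. What is left over misses $\Sigma$, and so misses $\{|\vr-v|<2d,\ |s|<2d\}$. In this set $W$ is therefore a disjoint union of pieces of height $h\le CL^3\delta\sqrt R=o(d)$ over planes $P_i$. Let $\theta_i$ be their multiplicities, and let $\alpha_i\le2\gamma_2$ be the angle between $P_i$ and $\be$ at radius $v$.

Projecting such a piece to its great circle changes $\vr$ by $O(\alpha_ih+h^2/R)$ and changes $\be$ by $O(h/R)$. The mean of $|T-P_i|^2$ is $O(h^2/d^2)$. Along a great circle $\sin\vr\sin\alpha$ is constant, so the angle changes by $O(\alpha_id/R)$ across the band. Apply Lemma \ref{height}(c), and use $\alpha_ih/d\le\lambda\alpha_i^2+\mathcal N$. We get
\[
F(v)=\sum\theta_i\cos\alpha_i+O(\mathcal E),\quad A(v)=\sum\theta_i\frac{\sin^2\alpha_i}{\cos\alpha_i}+O(\mathcal E),\quad\mathcal E=\lambda\sum\theta_i\alpha_i^2+\mathcal N .
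\]
Since $F$ is close to $Q$, the integer $\sum\theta_i$ equals $Q$. Thus at regular radii
\begin{equation}\label{quant}
f=(1+O(\lambda))\sum\theta_i(1-\cos\alpha_i)+O(\mathcal N),\qquad A\ge(2-C\lambda)f-C\mathcal N .
\end{equation}

Let $v_1<v_2$ be regular radii in the range. By \eqref{quant}, $f(v_2)\ge-C\mathcal N$. So \eqref{ode} gives
\begin{equation}\label{energy}
\int_{v_1}^{v_2}A\le CR\,(f_+(v_1)+\mathcal N).
\end{equation}
Also $f'\le-(2-C\lambda)\mathbf 1_{\rm regular}\,f\cot v+C\mathcal N/R+\mathcal R$. Integrating, and using \eqref{irr} and \eqref{energy}, we obtain
\begin{equation}\label{step}
f_+(v_2)\sin^2v_2\le\big(1+C\lambda+Cf_+(v_1)\big)f_+(v_1)\sin^2v_1+C\mathcal NR^2 .
\end{equation}

Start from a regular radius in $J_0$ at which $A\le Cw^2/R_0^2$. There $f\le C(w^2/R_0^2+\mathcal N)$. Iterate \eqref{step} with ratios $v_2/v_1\in[2,4]$, changing $d$ at radii that are regular for both values. By \eqref{quant}, such a change alters $f$ by $O(\lambda f_++\mathcal N)$. There are $O(L)$ steps. Each gives $f_+(v_2)\le\frac12f_+(v_1)+C\mathcal N$, so the product of the factors in \eqref{step} is bounded. Hence $f_+\le C(w^2+\ep_0^2R)/R^2$ at each of these radii, and \eqref{energy} completes the proof.
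\end{proof}

The next lemma converts integral bounds into bounds on position. Put
\[
Z(R)=\Sigma\cap W\cap\{R\le\vr\le2R\}.
\]

\begin{lemma}\label{move}
Let $W$ be a piece in $\{R/2<\vr<8R,\ |s|<d\}$, where $\delta^{1/100}R\le d\le R/L^2$ and $R\gtrsim\delta^{7/5}$. Suppose that $\int_W\psi_d|\be^\perp|^2dm\le\gamma_1R$. Let $|\nabla f|\le1$, and let
\[
a\ge\delta\sqrt R,\qquad a^2\ge R\int_W\psi_d|(\nabla f)^T|^2dm .
\]
Then $f(Z(R))$ and $f(Z(2R))$ are at Hausdorff distance at most $Ca$, and each is covered by $C$ balls of radius $Ca$. Here $C=C(N,\Lambda)$.
\end{lemma}
\begin{proof}
Let $p$ lie in one of the two sets, and take $g$ from Lemma \ref{values} with radius $R/4$ and with $Ca$ in place of $a$. Use $Y=g\phi(\vr)\be$ in \eqref{tan}, with $\phi'=\phi_1-\phi_2$. Here $0\le\phi_i\le C/R$ have integral 1, $\phi_1\ge c/R$ within $R/8$ of $\vr(p)$, and $\phi_2$ is supported in the annulus of the other set.

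The term containing $\phi_1$ is at least a fixed positive constant. The terms containing $\be^\perp$ or $\nabla g$ are much smaller, if $\gamma_1$ is small and $C$ is large. The remaining errors are $o(1)$. Hence $\int g\phi_2\psi_d\,dm\ge c$. By \eqref{transport}, the other set has $\nu$-measure at least $cR$ where $|f-f(p)|\le Ca$. Both assertions follow.
\end{proof}

\section{Finiteness of the number of junctions}
Let $\gamma=\gamma(N,\Lambda)$ be much smaller than $\gamma_1$.

\begin{define}
A \emph{tube} with apex $z$ and range $(a,b)$, where $\delta^{7/5}\lesssim a<b\le\frac1{10}$, is a piece $W$ in $\{a<\vr<b,\ |s|<c\vr\}$, with $c>0$ fixed, such that the directions of all points of $\Sigma\cap W$ lie within $\gamma$ of one direction. Its \emph{core} is $\Sigma\cap W\cap\{2a\le\vr\le b/2\}$. It is \emph{flat} if $|y_P|\lesssim\tau(\vr)$ on $\Sigma\cap W$ for some plane $P\ni z$.

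A subset of $\Sigma$ is \emph{tame} if, along a subsequence, it is covered by a fixed number of cores of flat tubes and balls of radius $\delta^{4/3}$.
\end{define}

Consider a limit net of a tube, at any scale inside its range, and let $\alpha$ be its angle with $\be$. Testing its stationarity with $\phi^2\nabla|y|^2$ gives $\int\sin^2\alpha\le C\gamma^2$. By \eqref{radial}, its radial flux $\sum\theta_i\cos\alpha_i$ then stays within $C\gamma^2$ of an integer $Q$. This integer is the same at overlapping scales, hence at all scales. We call it the \emph{multiplicity} of the tube.

It follows that the intervals $[R,2R]$ well inside the range are $Q$-calm. A ball of radius $\sigma$ has length at most $2\sigma Q+C\gamma^2$ in such a limit net, so by monotonicity all densities are at most $Q$. Multiplicities of disjoint tubes add, and a tube with nonempty core has $Q\ge1$. These remarks remain true with $C\gamma$ in place of $\gamma$.

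\begin{lemma}\label{tube}
Let $W$ be a tube of multiplicity $Q$. Suppose that the cores of all tubes of smaller multiplicity are tame. Then there are $\ell\le b$ and a fixed $C$ such that the set
\[
\Sigma\cap W\cap\{Ca\le\vr\le10^{-3}b\}\setminus\{\ell/C\le\vr\le C\ell\}
\]
is tame. If $\ell/a\to\infty$, then $\tau(\ell)\lesssim a$, and the part of $\Sigma\cap W$ where $\vr\approx\ell$ and $\vr\le b/200$ has height $\lesssim a$ over a plane.
\end{lemma}
\begin{proof}
We may assume that $b/a\to\infty$. Let $w\lesssim a$ be the least height over a plane of
\[
Z_0=\Sigma\cap W\cap\{2^6a\le\vr\le2^{11}a\}.
\]
If $w=o(a)$, move the apex to the nearest point of the optimal great circle. It moves by at most $C\gamma a$. In either case $\int A\lesssim(w^2+\ep_0^2a)/a$ on $[2^7a,2^8a]$: this follows from Lemma \ref{height}(a) if $w=o(a)$, and is trivial otherwise.

Let $R$ run over the numbers $2^ja$, from $2^9a$ to a last value $R_*\in[b/100,b/50]$. Put $\eta(R)=(w+\ep_0\sqrt R)/R$, which decreases geometrically. Apply Proposition \ref{out}, \eqref{dir} and Lemma \ref{move} with $f=cR\vartheta$. Each set $\vartheta(Z(R))$ is covered by $C$ balls of radius $C\eta(R)$, and is within Hausdorff distance $C\eta(R)$ of all later such sets. If the apex was moved, these directions are all within $o(1)$ of one direction, so this part of $W$ is again a tube.

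Let $\sigma=\diam\vartheta(Z(R_*))$, and let $P$ be spanned by the apex and one direction in this set. Then
\begin{equation}\label{tubeheight}
|y_P|\lesssim R(\sigma+\eta(R))\quad\text{on }Z(R).
\end{equation}

\noindent
{\bf The diverging range.} Let $M$ be large and fixed. Let $R_1$ be the first $R$ with $\sigma\ge M\eta(R)$, or $R_1=R_*$ if there is none. In the first case, the directions occurring for $R\ge R_1$ fall into two sets at distance $\gtrsim\sigma$, and both occur in every $Z(R)$. By \eqref{tubeheight} and Lemma \ref{height}(b), half of this gap persists in $\{|s|<c'\vr\}$ if $c'$ is small. So this part of $W$ is the union of two tubes of multiplicity less than $Q$. Their cores are tame.

\noindent
{\bf The flat range.} For $R\lesssim R_1$, \eqref{tubeheight} reads $|y_P|\lesssim w+\ep_0\sqrt R$. Where also $\tau(R)\gtrsim w$, we have a flat tube. Put $\ell=\min\{R_1,(w/\ep)^4\}$. For $R\lesssim\ell$ we then have $\ep_0\sqrt R\le\tau(R)\lesssim w$ and $|y_P|\lesssim w$. This proves the last assertion. It remains to treat $Ca\le\vr\le c\ell$ for a small fixed $c$, when $\ell/a\to\infty$.

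\noindent
{\bf The parallel range.} Let $r=2^ja\in[2^5a,c\ell]$ and $R=\min\{r/\lambda,\ell/10\}$. Let $z'$ be the point of $P\cap S$ at distance $2R$ from the apex along the tube, with polar coordinates $\vr',\vartheta'$. The part of $W$ between the apex and $z'$ is a piece in
\[
\{R/4<\vr'<2R-r/8,\ |s|<\lambda^2\vr'\}.
\]
The intervals $[R/2,R]$ and $[2R-r/3,2R-r/4]$ are $Q$-calm for it, as one sees from the limit nets at scales $R$ and $r$. On the first interval $\int A\lesssim w^2/R$, by Lemma \ref{height}(a). Proposition \ref{out} gives the same bound between the two intervals.

Now apply Lemma \ref{move} about the apex at scale $r$, with $f$ a fixed multiple of $R\vartheta'$. We have $y_P=\sin\vr'\,P^\perp\vartheta'$, and $\sin\vr'$ varies here by a factor $1+O(r/R)$. So $y_P(Z(r))$ and $y_P(Z(2r))$ are within $C\sqrt{r/R}\,w$ of each other, and are covered by $C$ balls of that radius. (For $r<2^9a$, the required bound $|y_P|\lesssim w$ follows from this same estimate, proceeding inward.)

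The sum of $\sqrt{r/R}$ over all $r$ is $\lesssim\sqrt c+L\sqrt\lambda$. On the other hand $\diam y_P(Z_0)\gtrsim w$. Indeed, otherwise a plane $P'$ as in Lemma \ref{height}(c) would contradict the definition of $w$. So for small $c$ the values of $y_P$ fall into two sets at distance $\gtrsim w$, and both occur in every $Z(r)$. By Lemma \ref{height}(b), this part of $W$ is again the union of two tubes of multiplicity less than $Q$.
\end{proof}

\begin{prop}\label{tame}
The set $\Sigma$ is tame.
\end{prop}
\begin{proof}
We prove the following statement by induction on the half-integer $\Theta$.

\smallskip\noindent
$(*_\Theta)$ \emph{Let $W$ be a piece at scale $r\gtrsim\delta^{7/5}$ whose limit net $\Gamma$ has density at most $\Theta$ at $p$. Then the part of $\Sigma\cap W$ corresponding to a neighborhood of $p$, depending only on $\Gamma$, is tame.}

\smallskip
The proposition then follows by compactness. The statement is trivial for $\Theta<1$. Note that $(*_Q)$ implies that cores of tubes of multiplicity at most $Q$ are tame. This follows by induction from Lemma \ref{tube}, because the parts of the core omitted there lie in three annuli of fixed ratio, where all limit densities are at most $Q$.

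Assume $(*_{\Theta-1/2})$, and let $p$ have density $\Theta$. We may assume that $r/\delta^{7/5}\to\infty$. Choose $b\approx r$ so small that $\Gamma$ is a cone about $p$ in the ball corresponding to radius $10b$. By the balance of forces, each ray of this cone has multiplicity at most $\Theta$, with equality only if the cone is a line.

Let $B$ be the ball in $S$ of radius $10^{-6}b$ whose center corresponds to $p$. We show that $\Sigma\cap W\cap\frac12B$ is tame. Let $w_0$ be the least number $4^j\delta^{7/5}$, $j\ge0$, such that
\begin{equation}\label{minimal}
\nu_W(B(z,w_0))\ge(2\Theta-\tfrac12)w_0\quad\text{for some }z\in B .
\end{equation}
Then $w_0=o(r)$. Fix such a point $z$, and let $\Gamma'$ be the limit net about $z$ at scale $w_0$.

\noindent
{\bf The inner region.} For every fixed $C$, the set $\Sigma\cap W\cap B\cap B(z,Cw_0)$ is tame. If $j=0$, it lies in a ball of radius $\delta^{4/3}$. If $j>0$, minimality and monotonicity show that $\Gamma'$ has density at most $\Theta-\frac14$ at limits of points of $B$. The density there is then at most $\Theta-\frac12$, and $(*_{\Theta-1/2})$ applies.

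\noindent
{\bf The neck.} The density of $\Gamma'$ at infinity is a half-integer not less than $\Theta-\frac14$. By \eqref{mv} it is at most the density of $\Gamma$ at the limit $p'$ of $z$. So both densities equal $\Theta$. Hence $p'=p$, or the cone is a line through $p'$. In either case $\Gamma$ is a cone about $p'$.

By \eqref{mv} again, the limit nets about $z$ at scales $w_0\ll R\le b$ are cones of density $\Theta$. Also $\Gamma'$ is close to such cones at large radii. So for $M$ large the intervals $[R,2R]$ with $Mw_0\le R\le b/4$ are $2\Theta$-calm. The mean of $A$ on the first of them tends to $0$ as $M\to\infty$.

By Proposition \ref{out} and Lemma \ref{move}, all the sets $\vartheta(Z(R))$ are as close as we wish to the set of directions of the rays of $\Gamma$, once $M$ is large. By Lemma \ref{limit}, $W\cap\{a<\vr<b/100,\ |s|<\vr\}$ is therefore a disjoint union of tubes, for some $a\approx w_0$. There is one tube for each ray, with the multiplicity of that ray. The cores of those of multiplicity less than $\Theta$ are tame.

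\noindent
{\bf Tubes of multiplicity $Q=\Theta$.} By Lemma \ref{tube} and the treatment of the inner region, only a zone $\vr\approx\ell$ with $w_0=o(\ell)$ remains. There the tube has height $\lesssim w_0$, and $\tau(\ell)\lesssim w_0$. Since $\tau(\delta^{7/5})\gg\delta^{7/5}$, we have $j>0$.

Use Lemma \ref{height} to split the tube, in boxes of radius $\theta\ell$ centered in $\frac12B$, into pieces of height at most $C\sqrt\theta w_0$ over planes $P'$. Suppose that one of them had multiplicity $Q$. Each of its points in $\Sigma$ lies in $B(x,w_0/4)$ for $x$ in an arc of $P'\cap S$ of length at least $(2-C\theta)w_0/4$. Average over an arc of length $\theta\ell/2\gg w_0$, which lies in $B$. We find $x\in B$ with
\[
\nu_W(B(x,w_0/4))\ge(2Q-C\theta-o(1))\,w_0/4 .
\]
For small $\theta$ this contradicts the minimality in \eqref{minimal}. So all these pieces have multiplicity at most $Q-1$, and $(*_{\Theta-1/2})$ applies to them.
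\end{proof}

\section{The \L ojasiewicz inequality: Proof of Theorem~\ref{loj}}
Fix a covering of $\Sigma$ as in Proposition \ref{tame}. We may assume that the planes, apexes and centers occurring in it converge. Choose a plane $P_0$ whose projection is injective on each limit plane and does not annihilate any limit center. Then $\xi=\xi_{P_0}$ is smooth near $\Sigma$, and its derivative along each of the great circles is bounded away from $0$. We orient these circles by $\xi$.

Call a value of $\xi$ \emph{exceptional} if it is taken at an apex or a center, or if it is a multiple of $2\pi/M$, where $M$ is large and fixed. The number of exceptional values is bounded. Put
\[
\ell_*=\delta^{6/5},\qquad\mathcal S(v,r)=\{|\xi-v|<r,\ |s|<r\}.
\]
By \eqref{param}, $\tau(\ell_*)=o(\ell_*)$. A \emph{sheet} in $\mathcal S(v,r)$ is a piece of height $\lesssim\tau(r)$ over a plane which is within $o(1)$ of one of the limit planes.

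\begin{lemma}\label{sheets}
Suppose that $r\gtrsim\ell_*$, and that $r$ is at most a small fixed multiple of the distance from $v$ to the exceptional values. Then $\spt\|V\|\cap\mathcal S(v,r)$ is a disjoint union of sheets of bounded total multiplicity. For every $v$ and every fixed $C$, we have $\nu(\{|\xi-v|\le C\ell_*\})\lesssim\ell_*$.
\end{lemma}
\begin{proof}
Suppose that the core of a flat tube meets $\mathcal S(v,4r)$ at distance $R\ge Cr$ from its apex. By Lemma \ref{height}(b), the nearby part of the tube is a sheet in $\mathcal S(v,cR)$ of bounded multiplicity.

For a small fixed $\theta$, Lemma \ref{height} splits a sheet of height $C_1\tau(R')$ in $\mathcal S(v,R')$ into sheets in $\mathcal S(v,\theta R')$ of height at most $C\sqrt\theta\,C_1\tau(R')\le C_1\tau(\theta R')$. The multiplicities add, and the planes change by $O(\tau(R'))$, which is summable. Iterating, we cover the part of the core in $\mathcal S(v,4r)$ by sheets of bounded total multiplicity.

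Under the first hypothesis, these sheets cover $\Sigma\cap\mathcal S(v,4r)$. What is left of the support is a piece that misses $\Sigma$, and so misses $\mathcal S(v,2r)$. Successive differences give the disjoint decomposition.

For the second assertion take $r\approx\ell_*$. The sheets have measure $O(\ell_*)$, and the remaining points lie within $O(\ell_*)$ of an apex or a center.
\end{proof}

Consider $n$ geodesic segments in $S$ with lengths in $(0,1)$ and endpoints $x_1,\dots,x_{2n}$. Let $\mathcal L(x_1,\dots,x_{2n})$ be their total length. For a tangent vector $\eta=(\eta_i)$ to $S^{2n}$, put $|\eta|=\max|\eta_i|$. Let $[\eta]\ge|\eta|$ be the least number with $|\eta_i-\eta_j|\le[\eta]\,|x_i-x_j|$ for all $i,j$.

\begin{prop}\label{net}
There is a configuration of a fixed number of segments such that $|\mathcal L-\nu(S)|\lesssim\ell_*$ and, for all $\eta$,
\begin{equation}\label{almost}
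|d\mathcal L(\eta)|\lesssim\ep\,|\eta|^{1/4}[\eta]^{3/4}+\ell_*[\eta].
\end{equation}
\end{prop}
\begin{proof}
{\bf Construction.} Let $v_-<v_+$ be consecutive exceptional values with $v_+-v_->4\ell_*$. Choose $v_-+\ell_*=v_0<\dots<v_J=v_+-\ell_*$ so that $\ell_j=v_{j+1}-v_j$ is comparable to a small fixed multiple of $\dist(v_j,\{v_\pm\})$. We require consecutive $\ell_j$ to differ by a factor at most 2, and we put $\ell_J=\ell_{J-1}$.

Decompose the support in each $\mathcal S(v_j,10\ell_j)$ into sheets. A \emph{gate} at $v_j$ is the intersection, within $\mathcal S(v_j,\ell_j/4)$, of a sheet of index $j$ with one of index $j-1$. At $v_0$ we use only the sheets of index $0$. For each gate $G$ of positive multiplicity, let $p_G$ be the point with $\xi(p_G)=v_j$ on the great circle of one of its sheets.

The multiplicity of a sheet $D$ of index $j<J$ is the sum of the multiplicities of its gates at $v_j$, and also of those at $v_{j+1}$. So we may join the corresponding points $p_G$ in pairs, counted with multiplicity. This produces a bounded number of broken geodesics from $\xi=v_0$ to $\xi=v_J$.

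The plane of the $j$th arc of such a curve is within $O(\tau(\ell_j)/\ell_j)=O(\ep\ell_j^{-3/4})$ of the plane of its sheet. Two sheets sharing a gate have planes that close as well. The $\ell_j$ grow geometrically from both ends. So the plane of the $j$th arc is within $O(\ep\ell_j^{-3/4})$ of that of the longest arc, and hence of that of the segment joining the ends of the curve. Replace each broken geodesic by this segment. The length changes by
\[
O\Big(\sum_j\tau(\ell_j)^2/\ell_j\Big)=O(\ep^2\ell_*^{-1/2})=o(\ell_*).
\]

\noindent
{\bf The length.} Let $\chi_0$ be a smooth step function, rising from $0$ to $1$ on a short fixed interval, with $\chi_0-\frac12$ odd. On a gate $G$ at $v_j$ put
\[
\chi_j=\chi_0\big((\xi_P-\xi_P(p_G))/\ell_j\big),
\]
where $P$ is the plane of one of its sheets. Extend $\chi_j$ by $0$ before the gates and by $1$ after them. Using the plane $P'$ of the other sheet changes $\chi_j$ by $O(\tau(\ell_j)^2/\ell_j^2)$. Indeed, the derivative of $\xi_P-\xi_{P'}$ is $O(|P-P'|^2)$ along the circle and $O(|P-P'|)$ across it.

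Let $D$ be a sheet of index $j$ with plane $P$. Up to the error just found, $\chi_j-\chi_{j+1}$ is a function of $\xi_P$ on $D$, plus a compactly supported function of $\xi_P$ on each gate of $D$. Apply Lemma \ref{height}(c) to $D$ and to the gates. With $\theta_G$ the multiplicity of $G$, we get
\[
\nu_D(\chi_j-\chi_{j+1})=\sum_{G\text{ at }v_{j+1}}\theta_G\,\xi_P(p_G)-\sum_{G\text{ at }v_j}\theta_G\,\xi_P(p_G)+O\big(\tau(\ell_j)^2/\ell_j\big).
\]
Up to the same error, this is the length of the arcs belonging to $D$. Now sum over $D$, $j$ and the intervals. The part of $\nu$ not accounted for is $O(\ell_*)$ by Lemma \ref{sheets}. So $|\mathcal L-\nu(S)|\lesssim\ell_*$.

\noindent
{\bf The forces.} Let $F_i=\partial\mathcal L/\partial x_i$, a unit tangent to the segment at $x_i$. Let $\mathcal U$ be a proper subset of the endpoints, at distance $g$ from the others, with $\diam\mathcal U=o(g)$. We claim that for skew matrices $\Omega$ with $|\Omega|\le1$,
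\begin{equation}\label{force}
\Big|\sum_{i\in\mathcal U}F_i\cdot\Omega x_i\Big|\lesssim\ep g^{-3/4}+\ell_*/g .
\end{equation}
We may assume that $\ell_*=o(g)$. Fix $x\in\mathcal U$ and a small $c$. Each point of $\Sigma$ with $|\xi-\xi(x)|\le2cg$ lies within $Ccg$ of an endpoint. This is clear from the construction, except within $O(\ell_*)$ of the exceptional values. Those points have measure $o(g)$, so Lemma \ref{limit} covers them too. Hence the part of the support in $\mathcal S(\xi(x),cg)$ within $g/2$ of $x$ is a piece $W$.

Choose two values of $\xi$ well inside this slab, one on each side of $\xi(x)$, at distance $\gtrsim g$ from the exceptional values. Let $\phi(\xi)$ equal 1 between them and drop to $0$ near each, over a short interval of length $\approx g$. Use $Y=\phi\,\Omega\omega$ and $\zeta=\psi_{c'g}$, with $c'$ small, in \eqref{tan} on $W$. Since $\Omega\omega$ is a Killing field,
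\[
\int_W\zeta\,(\nabla\phi)^T\cdot\Omega\omega\,dm=O(\delta g^{-1/2}).
\]
The integrand is supported on sheets with $\ell_j\approx g$. By Lemma \ref{height}, each sheet contributes its multiplicity times $\pm\mathbf t\cdot\Omega\omega$, up to $O(\tau(g)/g)$, where $\mathbf t$ is the unit tangent of its great circle. The quantity $\mathbf t\cdot\Omega\omega$ is constant along any great circle. Counted with multiplicity, these sheets correspond exactly to the segments with just one endpoint in $\mathcal U$. Segments with both endpoints in $\mathcal U$ contribute zero to \eqref{force}. This proves the claim.

\noindent
{\bf Conclusion.} Partition the set of all endpoints by the relation that two points are at distance $o(\text{diameter of the set})$. Repeat within each class until the diameters vanish. Every class $\mathcal U$ so obtained satisfies the hypothesis of \eqref{force}, with $g$ comparable to the diameter of its parent $\mathcal U'$.

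In each class choose a point $x_i$, and let $\Omega_{\mathcal U}=\eta_i\otimes x_i-x_i\otimes\eta_i$, so that $\Omega_{\mathcal U}x_i=\eta_i$. Then $|\Omega_{\mathcal U}-\Omega_{\mathcal U'}|\lesssim\min\{|\eta|,g[\eta]\}$. Write each $\eta_i$ as a telescoping sum over the classes containing $x_i$. The term belonging to the whole set vanishes, by rotation invariance of $\mathcal L$. Applying \eqref{force} to the other terms gives \eqref{almost}.
\end{proof}

\begin{lemma}\label{finite}
Given $n$ and $\mathcal L_0\in\R$, there is $\beta_0>0$ such that, whenever $v=|\mathcal L-\mathcal L_0|$ is positive and sufficiently small, there is a vector $\eta$ with
\[
d\mathcal L(\eta)=v,\qquad[\eta]\le v^{-1/10},\qquad|\eta|\,[\eta]^3\le v^{\beta_0}.
\]
\end{lemma}
\begin{proof}
We use two properties of globally subanalytic sets \cite{DM}: they admit definable choice, and their curves have convergent Puiseux expansions. Treat the two signs of $\mathcal L-\mathcal L_0$ separately. For a configuration $x$, let $f(x)$ be the minimum of 1 and the infimum of $|\eta|[\eta]^3$ over those $\eta$ that satisfy the first two conditions. Then $f$ is globally subanalytic.

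Either small values of $v$ do not occur, or all small values occur. In the second case there is a subanalytic curve $x(v)$, with $\mathcal L(x(v))=\mathcal L_0\pm v$, along which $f$ is at least half its supremum on that level set. Take $\eta=\pm v\,x'(v)$, so that $d\mathcal L(\eta)=v$. The Puiseux expansion of $x(v)$ gives $|\eta|\le Cv^{2\beta_0}$ for some $\beta_0>0$. The expansions of the differences $x_i(v)-x_j(v)$ give $[\eta]\le C$. So $f\le Cv^{2\beta_0}$ on the whole level set.
\end{proof}

\begin{proof}[Proof of Theorem \ref{loj}]
Let $\mathcal L_0=\lim\nu(S)$, which lies in $\mathcal D$ by Lemma \ref{limit}. By Proposition \ref{net} and Lemma \ref{finite}, $v=|\mathcal L-\mathcal L_0|$ is zero or satisfies
\[
v\lesssim\ep v^{\beta_0/4}+\delta^{6/5}v^{-1/10}.
\]
Recall that $\ep=\delta^{1-o(1)}$. We have proved that every sequence with $\delta_k\to0$ has a subsequence along which
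\begin{equation}\label{seq}
|\bm(V_k)-\mathcal L_0|\le\delta_k^{1+\beta}\quad\text{for some }\beta>0\text{ and }\mathcal L_0\in\mathcal D .
\end{equation}
Suppose that lengths $\mathcal L_k\in\mathcal D$ converge to a number $\mathcal L_0$ different from all of them. The corresponding cones, with $\delta_k=|\mathcal L_k-\mathcal L_0|$, would violate \eqref{seq}. So $\mathcal D$ has no finite accumulation point.

If the second assertion were false, there would be $V_k$ and $\delta_k<1/k$ with $\dist(\bm(V_k),\mathcal D)>\delta_k^{1+1/k}$. This also contradicts \eqref{seq}.
\end{proof}

\section{Uniqueness of tangent flows: Proof of Theorem~\ref{main}}
We return to the notation of Sec.\,3.

\begin{lemma}\label{crit}
If $G_X(r)-\Theta(X)=O(|\log r|^{-a})$ for some $a>1$, then the tangent flow at $X$ is unique.
\end{lemma}
\begin{proof}
Put $r=e^{-\sigma/2}$ and $\mu_\sigma=\mu_{X,r}$. In the rescaled variables let $\rho=(4\pi)^{-1}e^{-|x|^2/4}$, $\Psi=H+x^\perp/2$ and $q(\sigma)^2=\int\chi|\Psi|^2\rho\,d\mu_\sigma$. By \eqref{huisken}, $\int_\sigma^\infty q^2=O(\sigma^{-a})$. Cauchy--Schwarz on dyadic intervals gives $\int^\infty q<\infty$.

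For $0\le\phi\in C^2_c(\R^N)$, (A3) gives, in the integrated sense and for large $\sigma$,
\begin{align*}
\frac d{d\sigma}\int\phi\rho\,d\mu_\sigma&\le\int(\nabla\phi-\phi\Psi)\cdot(\Psi+e^{-\sigma/2}u^\perp)\,\rho\,d\mu_\sigma\\
&\le C\big(q(\sigma)+e^{-\sigma/2}\big).
\end{align*}
The integral on the left is nonnegative, so it converges as $\sigma\to\infty$.
\end{proof}

Let $M$ be a large integer. A \emph{cube of generation $j$} is a cell of the space-time grid with spatial side $M^{-j}$ and time length $M^{-2j}$. Put $r_j=\sqrt NM^{-j}$. Given a finite measure $\mu$ and $\eta>0$, call a child $Q'$ of a cube $Q$ \emph{heavy} if $\mu(Q')\ge\eta\mu(Q)>0$. Call $Q$ \emph{rich} if it has more than $C_NM$ heavy children, where $C_N$ is a large dimensional constant.

A rich cube of generation $j$ has three heavy children with the following property: any three points chosen from them, together with any point of $Q$, are $\gamma$-spread at scale $r_j$, where $\gamma=\gamma(N,M)$. Indeed, this is clear unless all heavy children lie in two adjacent time layers. In that case take two heavy children at maximal spatial distance. Only $C_NM$ children of these layers lie within $100N$ side lengths of the line through them, so a third heavy child lies farther away.

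\begin{lemma}\label{rich}
Suppose that $\mu$ gives measure at most $Cr^{1+\kappa}$ to parabolic balls of radius $r$, where $\kappa>0$. There are $M,\eta,\epsilon>0$, depending only on $N$ and $\kappa$, with the following property. For $\mu$-a.e.\ $X$ and all large $J$, at least $\epsilon J$ of the first $J$ cubes containing $X$ are rich.
\end{lemma}
\begin{proof}
Call a step from a cube to a child special if the cube is rich or the child is not heavy. Within a unit cube, the number of cubes of generation $J$ reached with at most $3\epsilon J$ special steps is at most
\[
2^J(C_NM)^JM^{3(N+2)\epsilon J}\le M^{(1+\kappa/2)J},
\]
if $M$ is large and $\epsilon$ is small. Their total measure is $O(M^{-\kappa J/2})$. By Borel--Cantelli, a.e.\ $X$ eventually has more than $3\epsilon J$ special steps among the first $J$.

Take $\eta=\epsilon M^{-N-2}$. The conditional probability of a step to a child that is not heavy is then at most $\epsilon$. By the strong law for bounded martingale differences, a.e.\ $X$ eventually has at most $2\epsilon J$ such steps.
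\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathcal Z$ be the Borel set of those $X\in\mathcal K$ at which the hypothesis of Lemma \ref{crit} fails for every $a>1$. It suffices to show that $\mathcal Z$ has parabolic dimension at most 1, and then to exhaust $U\times I$ by compact sets. The assertion about times follows, since a parabolic ball of radius $r$ projects to an interval of length $2r^2$.

Suppose that the dimension exceeds 1. By Frostman's lemma in metric spaces \cite{Ho}, $\mathcal Z$ carries a nonzero finite measure $\mu$ as in Lemma \ref{rich}. Every restriction of $\mu$ satisfies the same bound. We may take $M\ge6$. Put
\[
E_j(X)=G_X(30r_j)-\Theta(X),\qquad D_j(X)=G_X(30r_j)-G_X(5r_j),
\]
so that $\sum_{j\ge J}D_j\le E_J$. By Egorov's theorem, after restricting $\mu$, we may assume that $E_j\to0$ uniformly.

Let $Q$ be a rich cube of large generation $j$. In each of its three chosen children, pick a point at which $D_j$ is at most its mean over that child. This mean is at most $\eta^{-1}$ times the mean over $Q$. Apply Proposition \ref{curv} to these points together with $X\in Q$, and then apply Theorem \ref{loj}. We obtain a fixed $p\in(1,2)$ such that, for some $r'\in[10r_j,20r_j]$,
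\begin{equation}\label{key}
\dist\big(2\pi G_X(r'),\mathcal D\big)^p\le C\Big(D_j(X)+\frac1{\mu(Q)}\int_QD_j\,d\mu\Big).
\end{equation}
Almost every $X$ lies in infinitely many rich cubes, so $2\pi\Theta(X)\in\mathcal D$. As $\mathcal D$ is locally finite, the left side of \eqref{key} is at least $E_{j+1}(X)^p$ for large $j$. Let $\mathcal R_j$ be the union of the rich cubes of generation $j$. Integrating and summing, we get
\begin{equation}\label{sum}
\sum_{j\ge J}\int_{\mathcal R_j}E_{j+1}^p\,d\mu\le C\int E_J\,d\mu\qquad\text{for large }J.
\end{equation}

Suppose that $E_j\le Cj^{-a}$ holds $\mu$-a.e.\ for some $a\ge0$. This is true for $a=0$. Let $b<a$. By \eqref{sum},
\[
\sum_jj^b\,\mathbf 1_{\mathcal R_j}(X)\,E_{j+1}(X)^p<\infty\qquad\text{for $\mu$-a.e. }X .
\]
By Lemma \ref{rich}, $X\in\mathcal R_j$ for at least $\epsilon J/3$ indices $j\in[\epsilon J/2,J]$ once $J$ is large. Since $E_j$ is nonincreasing, it follows that $E_J(X)=O(J^{-(1+b)/p})$ for a.e.\ $X$.

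Restrict $\mu$ to a set of positive measure on which this bound is uniform, and repeat the argument with the new measure. In this way $a$ can be replaced by any nonnegative number less than $(1+a)/p$. The fixed point of $a\mapsto(1+a)/p$ is $1/(p-1)>1$. So after finitely many steps we reach an exponent $a>1$ on a nonempty subset of $\mathcal Z$. This contradicts the definition of $\mathcal Z$.
\end{proof}

\section{Tangent cones at infinity}
Meeks \cite{Me} conjectured that a properly embedded minimal surface in $\R^3$ of quadratic area growth has a unique tangent cone at infinity. Gallagher \cite{Ga} proved this under additional hypotheses; for surfaces of density two see also \cite{Bi}. Theorem \ref{loj} bounds the mass from both sides, so it applies to this question as well.

\begin{thm}
Let $V$ be a stationary integral 2-varifold in $\{|x|>1\}\subset\R^N$, with $\|V\|(B_R(0)\setminus B_2(0))\le CR^2$ for all $R$. Then $V$ has a unique tangent cone at infinity.
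\end{thm}
\begin{proof}
By \eqref{flux} with $H=0$, the function $M_1$ is nondecreasing. It is bounded by the growth hypothesis, and
\[
f(\sigma):=M_1(\infty)-M_1(\sigma+)=2\int_{\{s>\sigma\}}|\omega^\perp|^2dm .
\]
Apply Theorem \ref{loj} to the dilation of $V$ by $e^{-j}$. For large $j$ we get $M_1(\infty)\in\mathcal D$ and
\[
f(j+3)^p\le C\big(f(j-3)-f(j+3)\big)
\]
with $p\in(1,2)$. Hence $f(j)=O(j^{-1/(p-1)})$. Since $1/(p-1)>1$, Cauchy--Schwarz on dyadic intervals of $s$ gives $\int_{\{s>1\}}|\omega^\perp|\,dm<\infty$.

By \eqref{flux}, $M_\phi(s)$ therefore converges as $s\to\infty$ for every $\phi\in C^1(S)$. These limits determine the weight of any tangent cone at infinity. Being integral, the cone is determined by its weight.
\end{proof}

\begin{thebibliography}{99}
\bibitem{All} W. Allard, \emph{On the first variation of a varifold}, Ann. of Math. 95 (1972).
\bibitem{AA1} W. Allard, F. Almgren, \emph{The structure of stationary one dimensional varifolds with positive density}, Invent. Math. 34 (1976).
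\bibitem{AA2} W. Allard, F. Almgren, \emph{On the radial behavior of minimal surfaces and the uniqueness of their tangent cones}, Ann. of Math. 113 (1981).
\bibitem{BK} R. Bamler, B. Kleiner, \emph{On the multiplicity one conjecture for mean curvature flows of surfaces}, arXiv:2312.02106.
\bibitem{Bi} Y. Bi, \emph{Minimal surfaces with density two at infinity}, arXiv:2611.08212.
\bibitem{Br} K. Brakke, \emph{The motion of a surface by its mean curvature}, Princeton Univ. Press, 1978.
\bibitem{CHN} J. Cheeger, R. Haslhofer, A. Naber, \emph{Quantitative stratification and the regularity of mean curvature flow}, Geom. Funct. Anal. 23 (2013).
\bibitem{CS} O. Chodosh, F. Schulze, \emph{Uniqueness of asymptotically conical tangent flows}, Duke Math. J. 170 (2021).
\bibitem{CM1} T. Colding, W. Minicozzi, \emph{Generic mean curvature flow I; generic singularities}, Ann. of Math. 175 (2012).
\bibitem{CM2} T. Colding, W. Minicozzi, \emph{Uniqueness of blowups and \L ojasiewicz inequalities}, Ann. of Math. 182 (2015).
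\bibitem{CES} M. Colombo, N. Edelen, L. Spolaor, \emph{The singular set of minimal surfaces near polyhedral cones}, J. Differential Geom. 120 (2022).
\bibitem{DM} L. van den Dries, C. Miller, \emph{Geometric categories and o-minimal structures}, Duke Math. J. 84 (1996).
\bibitem{FH} H. Fang, Y. Han, \emph{Uniqueness of tangent flows in mean curvature flow (I), (II)}, arXiv:2611.22105, arXiv:2611.36928.
\bibitem{Ga} P. Gallagher, \emph{A criterion for uniqueness of tangent cones at infinity for minimal surfaces}, arXiv:1703.06819.
\bibitem{Ho} J. Howroyd, \emph{On dimension and on the existence of sets of finite positive Hausdorff measure}, Proc. London Math. Soc. 70 (1995).
\bibitem{Hu} G. Huisken, \emph{Asymptotic behavior for singularities of the mean curvature flow}, J. Differential Geom. 31 (1990).
\bibitem{Il} T. Ilmanen, \emph{Singularities of mean curvature flow of surfaces}, 1995, arXiv:2601.21133.
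\bibitem{KaT} K. Kasai, Y. Tonegawa, \emph{A general regularity theory for weak mean curvature flow}, Calc. Var. PDE 50 (2014).
\bibitem{KiT} L. Kim, Y. Tonegawa, \emph{On the mean curvature flow of grain boundaries}, Ann. Inst. Fourier 67 (2017).
\bibitem{Ko} J. Kol\'a\v r, \emph{Non-unique conical and non-conical tangents to rectifiable stationary varifolds in $\R^4$}, arXiv:1303.3677.
\bibitem{Ku} K. Kurdyka, \emph{On gradients of functions definable in o-minimal structures}, Ann. Inst. Fourier 48 (1998).
\bibitem{LW} Y. T. Liu, M. Workman, \emph{Parabolic rectifiability of the Brakke flow}, arXiv:2606.22441.
\bibitem{LSS} J. Lotay, F. Schulze, G. Sz\'ekelyhidi, \emph{Neck pinches along the Lagrangian mean curvature flow of surfaces}, preprint, 2022.
\bibitem{Me} W. Meeks, \emph{Global problems in classical minimal surface theory}, Clay Math. Proc. 2 (2005).
\bibitem{OA} OpenAI, \emph{Uniqueness of tangent flows at the first singular time of embedded surface mean-curvature flow}, preprint, 2026, github.com/openai/math.
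\bibitem{SSS} T. Sahlsten, P. Shmerkin, V. Suomala, \emph{Dimension, entropy and the local distribution of measures}, J. London Math. Soc. 87 (2013).
\bibitem{Sch} F. Schulze, \emph{Uniqueness of compact tangent flows in mean curvature flow}, J. Reine Angew. Math. 690 (2014).
\bibitem{Si1} L. Simon, \emph{Asymptotics for a class of non-linear evolution equations, with applications to geometric problems}, Ann. of Math. 118 (1983).
\bibitem{Si2} L. Simon, \emph{Cylindrical tangent cones and the singular set of minimal submanifolds}, J. Differential Geom. 38 (1993).
\bibitem{Si3} L. Simon, \emph{Existence of surfaces minimizing the Willmore functional}, Comm. Anal. Geom. 1 (1993).
\bibitem{Si4} L. Simon, \emph{Rectifiability of the singular sets of multiplicity 1 minimal surfaces and energy minimizing maps}, Surveys in Differential Geometry II (1995).
\bibitem{ST} S. Stuvard, Y. Tonegawa, \emph{The epsilon-regularity theorem for Brakke flows near triple junctions}, arXiv:2510.02969.
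\bibitem{TW} Y. Tonegawa, N. Wickramasekera, \emph{The blow up method for Brakke flows: networks near triple junctions}, Arch. Ration. Mech. Anal. 221 (2016).
\bibitem{Va} L. Vaserstein, \emph{On systems of particles with finite-range and/or repulsive interactions}, Comm. Math. Phys. 69 (1979).
\bibitem{Wh} B. White, \emph{Stratification of minimal surfaces, mean curvature flows, and harmonic maps}, J. Reine Angew. Math. 488 (1997).
\end{thebibliography}
\end{document}
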